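\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\II}{\mathrm{I\!I}}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Endpoint $L^p-L^2$ Fourier restriction estimates\\ for degenerate hypersurfaces in dimensions up to six}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
I.A. Ikromov and D. M\"uller found the sharp $L^p-L^2$ Fourier restriction estimates for real analytic surfaces in $\R^3$. We show that for every subanalytic measure in $\R^n$, $n\le 6$, the $L^p-L^2$ estimate holds if and only if it passes Knapp's test. This covers real analytic submanifolds of any codimension, with no hypothesis on the curvature. Endpoints are included, and the constants are uniform in families. In particular, the endpoint Stein--Tomas inequality with affine surface measure holds for all polynomial hypersurfaces in these dimensions, with a constant depending only on the degree. The criterion is also proved in $\R^7$ for $p'>8/3$, and for two-dimensional surfaces in every $\R^n$.
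\end{abstract}

\tableofcontents

\section{Introduction}

Let $\mu$ be a measure carried by a submanifold $S$ of $\R^n$. We study the estimate
\begin{equation}\label{FRP}
\int |\widehat f|^2\dd\mu\le C\,\|f\|_{L^p(\R^n)}^2,\qquad f\in\mathcal S(\R^n),
\end{equation}
and we write $q=p'$ throughout. If $\mu$ is the surface measure on a compact hypersurface with non-vanishing Gaussian curvature, then by the theorem of Tomas and Stein \cite{To75} the estimate holds exactly for $q\ge 2(n+1)/(n-1)$. Strichartz \cite{Str77} observed that such estimates are space-time bounds for dispersive equations. When the curvature vanishes, Greenleaf's theorem \cite{Grl81} derives \eqref{FRP} from the decay of $\widehat\mu$. This gives the right range for convex hypersurfaces of finite line type \cite{Io99}, but not in general.

In three dimensions the problem was solved by Ikromov and M\"uller. Their result for analytic surfaces reads as follows. We refer to \cite{IM16} for the heights $h$ and $h^{\mathrm{res}}$, which we shall not need.

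\begin{theorem}[\cite{IM16}]
Let $S\subset\R^3$ be the graph of a real analytic function $\phi$ of finite type, with $\phi(0)=0$ and $\nabla\phi(0)=0$, in linearly adapted coordinates. Then \eqref{FRP} holds for the surface measure on a small neighbourhood of the origin if and only if $q\ge2(h(\phi)+1)$ when $\phi$ is adapted, and $q\ge 2(h^{\mathrm{res}}(\phi)+1)$ when it is not.
\end{theorem}

Palle \cite{Pa19,Pa20} extended large parts of this theory to mixed norms. In all of these works the necessary conditions come from Knapp's example, and sufficiency is proved by a detailed analysis of the singularities of a function of two variables. We are not aware of a sharp result in the literature for general analytic hypersurfaces in any dimension $n\ge4$.

A closely related question, going back to Sj\"olin's work on curves \cite{Sj74}, is whether the affine surface measure restores the Stein--Tomas exponent on degenerate hypersurfaces (see \cite{CZ02,KPV91}). In $\R^3$ this was proved for homogeneous polynomials by Carbery, Kenig, and Ziesler \cite{CKZ13} and for mixed homogeneous ones by Palle \cite{Pa20}. Li \cite{Li22} treated all smooth surfaces in $\R^3$, with an arbitrarily small loss.

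In this article we settle both questions, endpoints included, for $n\le6$. We do not classify singularities. Instead we prove directly that Knapp's necessary condition, in the form used by Oberlin \cite{Ob00} and Gressman \cite{Gr19}, is sufficient. We fall short of the problem in all dimensions, and the reason is explained at the end of Subsection \ref{planes}. Mixed norms are obtained only in the range stated in Theorem \ref{affine}.

Our main tool is polynomial partitioning \cite{GK15}, applied to wave packets as in Guth's work \cite{Gu16}. We apply it to a weak limit of almost extremal sets, so that only exact algebraic varieties appear. It gives a gain unless a variety contains unusually many pieces of planes, and in low dimensions such varieties can be described. The outcome is an estimate with a small loss, but with a gain for sets that are far from being convex. Estimates of this kind for the paraboloid go back to Bourgain and to Moyua, Vargas, and Vega \cite{MVV96}. We then use the gain to remove the loss. This step is reminiscent of Tao's use of sparse sets \cite{Ta99}, but it does not change the exponent.

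The article is organised as follows. Subsection \ref{concepts} introduces subanalytic measures and Subsection \ref{results} states the results. Section \ref{necessary} discusses the Knapp condition and reduces everything to the upper bound in Theorem \ref{main}. Section \ref{auxiliary} contains the wave packet decomposition and the geometric lemma, which is the only place where the dimension matters. The estimate with a loss is proved in Section \ref{local}, and the loss is removed in Section \ref{removal}.

We write $A\lesssim B$ if $A\le CB$, and $A\sim B$ if also $B\lesssim A$. Constants may depend on $n$, on $q$, and on the family of measures under consideration, but never on the individual measure. The closed ball of radius $r$ about the origin is $B_r$, and a \emph{plane} is an affine subspace. We fix $2<q<\infty$ and put
\[
\alpha=2/q,\qquad \gamma=1-2/q .
\]

\subsection{Fundamental concepts and basic assumptions}\label{concepts}

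By \emph{subanalytic} we mean globally subanalytic, that is, definable in the o-minimal structure $\R_{\rm an}$. This includes semialgebraic sets and functions, and analytic functions restricted to compact boxes.

A \emph{subanalytic family} $\M$ consists of finite, compactly supported measures $\mu_P$ on $\R^n$ of the form
\[
\int h\dd\mu_P=\int_{\R^l}h(\Phi(P,u))\,W(P,u)\dd u .
\]
Here $P$ ranges over a subanalytic set of parameters, and $\Phi$ and $W\ge0$ are subanalytic in $(P,u)$. The family has \emph{dimension at most $k$} if each of the sets $\Phi(P,\{W(P,\cdot)>0\})$ has. By adding parameters we may and shall assume that $\M$ is invariant under invertible affine maps. The \emph{Knapp constant} of $\mu$ is
\[
K(\mu)=\sup_\theta\frac{\mu(\theta)}{|\theta|^{2/q}},
\]
where $\theta$ ranges over all ellipsoids. By John's theorem, boxes or arbitrary convex bodies give a comparable quantity.

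We use freely the basic properties of o-minimal structures, namely cell decomposition, definable choice, and uniform finiteness \cite{vdD98}. We also need the following three theorems, all of which hold uniformly in parameters.
\begin{enumerate}
\item[(P1)] \emph{Preparation} \cite{LR97}. Given finitely many subanalytic functions $h_i(P,v)\ge0$, $v\in\R$, there is a finite partition into cells on each of which $h_i\sim c_i(P)|v-\vartheta(P)|^{r_i}$. The $c_i$ and $\vartheta$ are subanalytic, the $r_i$ are rational, and $v-\vartheta$ has constant sign.
\item[(P2)] \emph{Parametrisation} (Yomdin--Gromov, see \cite{PW06}). A subanalytic subset of $B_1$ of dimension at most $k$ is covered by $O(1)$ images of $(0,1)^k$ under maps of $C^2$ norm $O(1)$.
\item[(P3)] \emph{Integration} \cite{CLR00,CM11}. Finite integrals of subanalytic functions, as functions of the parameters, are definable in the o-minimal structure $\R_{\rm an,exp}$.
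\end{enumerate}

\subsection{The main results}\label{results}

\begin{theorem}\label{main}
Let $\M$ be a subanalytic family of measures on $\R^n$ and let $2<q<\infty$. Assume that
\begin{enumerate}
\item[(a)] $n\le6$, or
\item[(b)] $n=7$ and $q>8/3$, or
\item[(c)] $n$ is arbitrary and $\M$ has dimension at most two.
\end{enumerate}
Then for $\mu\in\M$ the best constant in \eqref{FRP} is comparable to $K(\mu)$. Moreover, with the Lorentz norm on the right hand side,
\begin{equation}\label{lorentz}
\int|\widehat f|^2\dd\mu\lesssim K(\mu)\,\|f\|_{L^{p,2}}^2 .
\end{equation}
\end{theorem}

\begin{theorem}\label{analytic}
Let $S$ be a real analytic submanifold of $\R^n$ with surface measure $\sigma$, and let $\xi_0\in S$. Assume that (a) or (b) holds, or that $\dim S\le2$. Then \eqref{FRP} holds for $\sigma$ restricted to some neighbourhood of $\xi_0$ if and only if, for some neighbourhood $U$ of $\xi_0$,
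\[
\sigma(U\cap\theta)\le C|\theta|^{2/q}\qquad\text{for all boxes }\theta\subset\R^n .
\]
\end{theorem}

No hypersurface in $\R^7$ admits an estimate with $q<8/3$. So for analytic hypersurfaces in $\R^7$ only the single exponent $q=8/3$ remains undecided.

\begin{theorem}\label{affine}
Let $d\le5$ and let $\phi$ be a real polynomial on $\R^d$ with Hessian determinant $\mathcal H_\phi$. Then
\begin{equation}\label{affineST}
\int_{\R^d}|\widehat f(\xi,\phi(\xi))|^2\,|\mathcal H_\phi(\xi)|^{\frac1{d+2}}\dd\xi\le C\|f\|_{L^p(\R^{d+1})}^2,\qquad p=\frac{2(d+2)}{d+4},
\end{equation}
where $C$ depends only on the degree of $\phi$. If $\phi$ is real analytic, the same holds on compact subsets of its domain, with $C$ depending on $\phi$ and the subset. For polynomials one also has the Strichartz estimates
\begin{equation}\label{strichartz}
\big\||\mathcal H_\phi(D)|^{\frac1{ds}}e^{it\phi(D)}u_0\big\|_{L^s_t(\R;L^r_x)}\le C\|u_0\|_{L^2},\qquad \frac2s+\frac dr=\frac d2,\quad 2\le r\le\frac{2(d+2)}d .
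\end{equation}
\end{theorem}

\section{Necessary conditions}\label{necessary}

\subsection{The Knapp example and the affine surface measure}

Let $\widehat f$ be a bump function adapted to an ellipsoid $\theta$ and equal to $1$ on it. Then $\|f\|_p^2\sim|\theta|^{\alpha}$, so \eqref{FRP} implies $K(\mu)\lesssim C$. Since $L^p\subset L^{p,2}$, only \eqref{lorentz} remains to be proved in Theorem \ref{main}. Theorem \ref{analytic} is the special case of the surface measure on a small closed coordinate box.

To deduce Theorem \ref{affine}, put $n=d+1$. The measure in \eqref{affineST} is the affine surface measure $\mu=|\mathcal G|^{1/(n+1)}\sigma$, where $\mathcal G$ is the Gaussian curvature. We recall why its Knapp constant is bounded for $\alpha=(n-1)/(n+1)$ (cf.\ \cite{Ob00}). A linear map $A$ multiplies affine surface measure by $|\det A|^\alpha$, so we may assume $\theta=B_1$. H\"older's inequality gives
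\[
\mu(B_1)\le\Big(\int_{B_1}|\mathcal G|\dd\sigma\Big)^{\frac1{n+1}}\sigma(B_1)^{\frac n{n+1}} .
\]
Both factors are $O(1)$ in a subanalytic family. For the first this holds because the Gauss map has bounded generic multiplicity, and for the second by Crofton's formula.

Polynomials of a given degree, restricted to cubes of arbitrary size, give a single subanalytic family. So Theorem \ref{main} yields \eqref{affineST}, and the analytic case follows in the same way. The dual of \eqref{affineST} is \eqref{strichartz} with $s=r$. The other cases follow by Stein's interpolation theorem from this one and the conservation of the $L^2$ norm.

\subsection{The Knapp constant at small scales}

Let $K_t(\mu)$ be defined like $K(\mu)$, but using only ellipsoids all of whose semi-axes are at least $t$. These are the Knapp examples that fit into a ball of radius $1/t$ in physical space.

\begin{lemma}\label{shrink}
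Let $\M$ have dimension at most $k$ and put $b=n-k$. Then for $t\ge1$
\[
K_t(\mu)\lesssim t^{\gamma(n+b)/2-b}K_1(\mu).
\]
\end{lemma}

\begin{proof}
Let $\theta$ have semi-axes at least $t$, and work in coordinates in which $\theta=B_1$. Apply (P2) to the part of the carrier of $\mu$ in $\theta$, and cut $(0,1)^k$ into cubes of side $t^{-1/2}$. By Taylor's formula this part is covered by $O(t^{k/2})$ ellipsoids with $k$ semi-axes $Ct^{-1/2}$ and $b$ semi-axes $Ct^{-1}$. Each of them contains a translate of $t^{-1}\theta$, so in the original coordinates it contains a unit ball. Therefore
\[
\mu(\theta)\lesssim t^{k/2}K_1(\mu)\big(t^{-(n+b)/2}|\theta|\big)^\alpha .
\]
Finally, $k/2=(n+b)/2-b$.
\end{proof}

\section{Auxiliary results}\label{auxiliary}

\subsection{Auxiliary results related to subanalytic measures}

For a measurable set $E\subset\R^n$ let $\eta_\mu(E)$ be the best constant in
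\[
\int|\widehat g|^2\dd\mu\le\eta_\mu(E)\|g\|_2^2,\qquad g\in L^2(E).
\]
If $E\subset B_n$, $\rho\ge1$, and $\mu$ is any finite measure, then
\begin{equation}\label{move}
\int\sup_{|\omega|\le\rho}|\widehat g(\xi+\omega)|^2\dd\mu(\xi)\lesssim\rho^n\eta_\mu(E)\|g\|_2^2,\qquad g\in L^2(E).
\end{equation}
Indeed, by Sobolev's embedding the supremum is dominated by $\sum_{|\beta|\le n}\int_{B_{\rho+1}}|\partial^\beta\widehat g(\xi+\omega)|^2\dd\omega$. Each $\partial^\beta\widehat g(\cdot+\omega)$ is the Fourier transform of a function in $L^2(E)$ of norm $O(\|g\|_2)$.

We call a function \emph{logarithmic} if it is a finite sum of products $h_0\prod_i\log(2+h_i)$ with subanalytic $h_i\ge0$.

\begin{lemma}\label{density}
Let $\M$ have dimension at most $k\ge1$. Each $\mu\in\M$ is the sum of a measure from a subanalytic family of dimension at most $k-1$ and of $O(1)$ subanalytic measures of the following form. After a permutation of the coordinates, the measure is $w(a)\dd a$ on a graph $\{(a,\varphi(a)):a\in U\}$. Here $U\subset\R^k$ is open, $\varphi$ is subanalytic and $C^2$ with $|D\varphi|\lesssim1$, and $w$ is comparable to a logarithmic function. The functions $h_i$ that define it are positive and $C^1$ on $U$. All these data are subanalytic in the parameters.
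\end{lemma}

\begin{proof}
Up to a set of lower dimension, the carrier of $\mu$ is a disjoint union of $O(1)$ such graphs. Fix one of them. The set where the map $u\mapsto a$ has rank less than $k$ is mapped to a set of lower dimension. Up to a null set, the rest splits into $O(1)$ pieces on which $a$ and $l-k$ of the variables $u_i$ are coordinates. Hence $w(a)$ is an integral of a nonnegative subanalytic function over the remaining variables.

It therefore suffices to show that a finite integral of a logarithmic function in one variable is comparable to a logarithmic function. By (P1) we need only consider
\[
\int_A^B c_0v^{r_0}\prod_i\log(2+c_iv^{r_i})\dd v,\qquad 0\le A<B\le\infty .
\]
After subdividing we may assume that each $c_iv^{r_i}-1$ has constant sign. Denote the integrand by $h$.

If $B\le2A$, the integral is comparable to $(B-A)h(B)$. Let $B>2A$. The integral is then comparable to $Bh(B)$ if $r_0>-1$, and to $Ah(A)$ if $r_0<-1$. If $r_0=-1$, each logarithm is comparable to a positive affine function of $\log v$. The integral is then comparable to $c_0\log(2+B/A)$ times the product of the logarithms at $v=\sqrt{AB}$.

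A final cell decomposition makes each $h_i$ either zero or positive and $C^1$. The vanishing ones can be dropped.
\end{proof}

\subsection{Wave packets}

For an operator $G$ we denote by $\|G\|_E$ its norm on $L^2(E)$.

\begin{proposition}\label{packets}
Let $\M$ have dimension at most $k\ge1$, put $b=n-k$, and let $L\ge n$. There are a constant $C_L$ and a subanalytic family $\M_L$ of dimension at most $k-1$ with the following property. For every $\mu\in\M$ there are a measure $\mu'\in\M_L$, a measure space $\mathcal Z$, a measurable family $(\pi_z)_{z\in\mathcal Z}$ of $b$-dimensional planes in $\R^n$, and a linear map $G:L^2(B_n)\to L^2(\mathcal Z)$ such that:
\begin{enumerate}
\item[(i)] $Gg(z)=0$ whenever $\dist(\pi_z,\supp g)>1/L$;
\item[(ii)] $\|G\|_E^2\lesssim\eta_\mu(E)\lesssim\|G\|_E^2+C_L\eta_{\mu'}(E)$ for all $E\subset B_n$;
\item[(iii)] $K_1(\mu')\le C_LK_1(\mu)$.
\end{enumerate}
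The implicit constants in (ii) do not depend on $L$.
\end{proposition}

\begin{proof}
We put the lower dimensional part in Lemma \ref{density} into $\mu'$. Taking direct sums, we may assume that $\mu$ is a single measure $w\dd a$ on a graph.

\textbf{The bad part.} Let $Y\subset U$ be the open set where $|D^2\varphi|>L^{-4}$ or $|\nabla h_i|>L^{-2}h_i$ for some $i$. We claim that $Y$ contains no ball of radius $\rho$, for some $\rho$ depending only on $L$ and $\M$.

Suppose that it does. By Fubini's theorem and uniform finiteness, there is a segment of length $\gtrsim\rho$ in a coordinate direction $e_j$ on which one of two things happens. Either an entry of $\partial_jD\varphi$ has constant sign and size $\gtrsim L^{-4}$, or some $\partial_j\log h_i$ has constant sign and size $\gtrsim L^{-2}$. For large $\rho$ the first contradicts $|D\varphi|\lesssim1$. The second contradicts (P1), by which $h_i$ is comparable to a constant on a subsegment of comparable length.

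Call $a\in U$ \emph{good} if its distance to $\partial U\cup\partial Y$ exceeds $\rho+L^2$. The ball of radius $L^2$ about a good point lies in $U\setminus Y$. If $a$ is not good, move it along a segment to a nearest point of $\partial U\cup\partial Y$, chosen subanalytically, and take the limit of $\varphi$ along the segment. This defines a subanalytic map from the bad part of the graph into a set of dimension less than $k$. It moves points by at most $C_L$. Let $\mu'$ be the image of the bad part of $\mu$. Then (iii) holds, and by \eqref{move} the bad part contributes at most $C_L\eta_{\mu'}(E)$ to $\eta_\mu(E)$.

\textbf{The good part.} Consider the cubes $I$ of a grid of side $L$ in $\R^k$ that contain a good point $a_I$. Let $\ell_I$ be the affine tangent map of $\varphi$ at $a_I$, with linear part $A_I$. For $|a-a_I|\le L^2$ we have $|\varphi-\ell_I|\lesssim1$ and $w\sim w_I$, a constant. Fix a Schwartz function $\chi$ with $|\chi|\ge1$ on $B_{\sqrt k}$ and $\supp\widehat\chi\subset B_1$. Define the measure $\mu^\flat$ by
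\[
\int h\dd\mu^\flat=\sum_Iw_I\int_{\R^k}h(a,\ell_I(a))\,\Big|\chi\Big(\frac{a-a_I}L\Big)\Big|^2\dd a .
\]
The good part of $\mu$ is dominated by a measure obtained from $C\mu^\flat$ by moving mass a distance $O(1)$. By \eqref{move},
\[
\eta_\mu(E)\lesssim\eta_{\mu^\flat}(E)+C_L\eta_{\mu'}(E).
\]

Conversely, the part of $\mu^\flat$ with $|a-a_I|\le L^2$ is dominated in the same sense by $C\mu$. The part with $|a-a_I|\sim2^iL^2$, $i\ge0$, has mass at most $C(2^iL)^{-2n-1}$ times the mass of $\mu$ over $I$. It lies within distance $O(2^iL^2)$ of every point of the graph over $I$. Applying \eqref{move} and summing in $i$, we get $\eta_{\mu^\flat}(E)\lesssim\eta_\mu(E)$.

Finally, let $\mathcal Z=\{I\}\times\R^k$. Let $Gg(I,\cdot)$ be the unitary inverse Fourier transform of
\[
a\mapsto w_I^{1/2}\chi\Big(\frac{a-a_I}L\Big)\,\widehat g(a,\ell_I(a)).
\]
Then $\|G\|_E^2=\eta_{\mu^\flat}(E)$, which proves (ii). Write $x=(x',x'')\in\R^k\times\R^b$. The function $a\mapsto\widehat g(a,\ell_I(a))$ is the Fourier transform of a function supported in $\{x'+A_I^Tx'':x\in\supp g\}$. So (i) holds with $\pi_{(I,y)}=\{x:x'+A_I^Tx''=y\}$.
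\end{proof}

\subsection{Manifolds containing many pieces of planes}\label{planes}

Fix $1\le k\le n$ and $b=n-k$. A \emph{flag} is a pair $(x,\pi)$, where $\pi$ is a $b$-dimensional plane and $x\in\pi$. For a set $\Gamma$ of flags we put $C_\pi=\{x:(x,\pi)\in\Gamma\}$.

We call $\Gamma$ \emph{simple} if it is a semialgebraic $C^1$ manifold, the map $(x,\pi)\mapsto x$ is a submersion of $\Gamma$ onto a manifold $Z\subset\R^n$, and one of the following holds.
\begin{enumerate}
\item[(H)] $Z$ lies in a hyperplane.
\item[(A)] There is a semialgebraic $C^1$ submersion $F:Z\to\R^m$ such that all sets $F(C_\pi)$ have dimension at most $\beta$, where $\beta<\gamma m$.
\item[(B)] There is a semialgebraic $C^1$ chart $F:Z\to\R^m$ such that all sets $F(C_\pi)$ have dimension at most $\beta$, where $\beta+\gamma(n+b)/2-b<\gamma m$.
\end{enumerate}
Here $m$ and $\beta\ge 0$ are integers.

\begin{lemma}\label{geometry}
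Assume that $n\le6$, or that $n=7$ and $q>8/3$, or that $k\le2$. Then every semialgebraic set of flags $\Gamma$ has an open dense semialgebraic subset each point of which has a simple neighbourhood in $\Gamma$.
\end{lemma}

The arguments below are local versions of classical ones of Severi and of C. and B. Segre on varieties containing many lines or plane curves (see \cite{Ro94}).

\begin{proof}
The maps $F$ that we construct have complexity bounded in terms of $\Gamma$. The set of points near which such a map exists, or near which (H) holds, is open and semialgebraic. So it suffices to show that it is dense, and we may pass to smaller open subsets of $\Gamma$ at will.

Thus we assume that $\Gamma$ is a connected analytic manifold and that both its projections have constant rank. Their images are manifolds $Z$ and $\Sigma$. We also assume that (H) fails. By analyticity, no open subset of $Z$ lies in a hyperplane. Put
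\[
\beta=\dim C_\pi,\qquad c=\dim Z-\beta,\qquad e=b-\beta,\qquad r=\gamma/\alpha=q/2-1 .
\]
Since $b<n$ and (H) fails, $c\ge1$. For a chart $F$ of $Z$, condition (A) reads $rc>\beta$ and condition (B) reads $r(k-2c)<2e$. It remains to consider the case
\begin{equation}\label{exceptional}
rc\le\beta,\qquad r(k-2c)\ge2e .
\end{equation}
Then $\beta\ge1$ and $k\ge2c$. Recall that $n=k+\beta+e$.

If $e=0$ and $c\ge3$, then $k\ge6$ and $n\ge7$. For $n=7$ this forces $\beta=1$ and $r\le1/3$, that is, $q\le8/3$. If $e\ge1$, then $k\ge3$ and $\beta(k-2c)\ge2ec$. If moreover $ec\ge2$, this gives $\beta+k-2c\ge4$, and so $n\ge8$. Under our hypotheses we are therefore left with
\[
(e,c)=(0,1),\qquad (e,c)=(0,2),\qquad (e,c)=(1,1).
\]

Suppose that $T_xC_\pi$ depends only on $x$. Then the $C_\pi$ are leaves of a foliation of $Z$. Intersecting the leaves with a fixed transversal plane gives a submersion $F$ that is locally constant on every $C_\pi$, and (A) holds. So we may assume that $T_xC_\pi$ varies with $\pi$ for fixed $x$.

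In all three cases $\dim Z<n$, so we may also assume that the second fundamental form $\II_x$ of $Z$ is nowhere zero. We shall use repeatedly that a nonzero quadratic form vanishes on at most two hyperplanes.

\textbf{Case 1. The $C_\pi$ are flat and $c=1$.} This includes $(e,c)=(0,1)$. Here $T_xC_\pi$ is a hyperplane of $T_xZ$ on which $\II_x$ vanishes. It cannot vary continuously with $\pi$, so this case does not occur.

\textbf{Case 2. $(e,c)=(0,2)$.} Now $k\ge4$, so $\dim Z=b+2\le n-2$. Let $W_x\subset T_xZ$ be the union of the spaces $T_xC_\pi$, over a connected set of $\pi$ near a given one. It has dimension at least $b+1$, and $\II_x$ vanishes on it. So it is a hypersurface in $T_xZ$.

Suppose that, for $x$ in an open set, $W_x$ is not contained in a hyperplane. Then all scalar components of $\II_x$ are multiples of one irreducible quadratic form. Thus $\II=Q\,\mathbf n$, with a unit normal field $\mathbf n$ and a form $Q$ of rank at least two. The Codazzi equation gives
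\[
Q(X,V)\nabla^\perp_Y\mathbf n=Q(Y,V)\nabla^\perp_X\mathbf n .
\]
Given $Y$, we can choose $X$ and $V$ with $Q(Y,V)=0\ne Q(X,V)$. Hence $\nabla^\perp\mathbf n=0$, and the space $T_xZ\oplus\R\mathbf n$ is constant. So $Z$ lies in a plane of dimension at most $n-1$, which is excluded.

We may therefore assume that $W_x$ spans a hyperplane $H_x$ of $T_xZ$, depending continuously on $x$. By analyticity $Z$ contains a neighbourhood of $x$ in $x+H_x$. For $y$ in this neighbourhood, $\II_y$ vanishes on both $H_x$ and $H_y$. After shrinking $Z$, the hyperplanes on which $\II_y$ vanishes form one continuous branch or two disjoint ones. Hence $H_y=H_x$ for $y$ near $x$. So the planes $x+H_x$ foliate $Z$, and each $C_\pi$ lies locally in a leaf. This gives (A).

\textbf{Case 3. $(e,c)=(1,1)$.} Now $\dim Z=b$ and $k\ge3$. By Case 1 we may assume that $C_\pi$ is a hypersurface in $\pi$ whose second fundamental form is nowhere zero. We take spans and intersections of planes in projective space.

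Since $T_xC_\pi$ varies with $\pi$, there is an open set of pairs $(\pi,\pi')\in\Sigma^2$ for which $C_\pi$ and $C_{\pi'}$ meet transversally, in dimension $b-2$. By analyticity, $\dim(\pi\cap\pi')\ge b-2$ for all pairs.

Suppose that $\dim(\pi\cap\pi')\ge b-1$ for all pairs. Then the planes of $\Sigma$ all lie in one plane of dimension $b+1$, or they all contain one plane of dimension $b-1$. The first contradicts the failure of (H). In the second case a generic point of $Z$ lies on only one plane of $\Sigma$, which is also excluded.

So for generic pairs $\Lambda=\pi\cap\pi'$ has dimension $b-2$, and $C_\pi\cap C_{\pi'}$ is open in $\Lambda$. Let $x\in C_\pi\cap C_{\pi'}$. The direction of $\Lambda$ is a hyperplane of $T_xC_\pi$ on which the second fundamental form of $C_\pi$ vanishes. Hence, for fixed $x$, the plane $\Lambda$ is locally independent of $\pi'$. By symmetry it is locally independent of $\pi$. Thus $\Lambda=\Lambda_x$ depends only on $x$, and $\Lambda_y=\Lambda_x$ for $y\in\Lambda_x$ near $x$. These planes foliate $Z$, and each $C_\pi$ is a union of leaves. We obtain a submersion $F:Z\to\R^2$ that maps the $C_\pi$ to curves. So (A) holds provided $\gamma>1/2$.

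To check this last condition we show that $k=3$. Fix $\pi$. Since $C_\pi$ spans $\pi$, it has three distinct leaves $\Lambda_1,\Lambda_2,\Lambda_3$ that span $\pi$. Choose $\pi_i\in\Sigma$ such that $C_{\pi_i}$ meets $C_\pi$ transversally along $\Lambda_i$. The span of $\pi_1$ and $\pi_2$ has dimension at most $b+2$. It meets $\pi$ in dimension at least $b-1$. Hence $\pi_1,\pi_2,\pi$ span at most $b+3$ dimensions. This holds for an open set of triples, and therefore for all triples in $\Sigma^3$.

Every plane of $\Sigma$ near $\pi$ is spanned by its intersections with $\pi_1,\pi_2,\pi_3$. So an open subset of $Z$ lies in the span of these three planes, and $n\le b+3$. Thus $k=3$. Now \eqref{exceptional} gives $r\ge2$, that is, $\gamma\ge2/3$.
\end{proof}

For $n=7$ and $q\le8/3$ one meets the further case $(\beta,c,e)=(1,3,0)$. It is realised by the lines on a codimension two linear section of the Grassmannian of lines in $\mathbb P^4$. This is where our method stops. We do not know whether Theorem \ref{main} holds in all dimensions.

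\section{The estimate with a loss}\label{local}

\subsection{Statement and first reductions}

For a convex body $\tau\subset\R^n$ let $K(\mu,\tau)$ be defined like $K(\mu)$, but using only translates of polars of centred ellipsoids contained in $\tau-\tau$. This quantity increases with $\tau$ and is at most $K(\mu)$. If $B_1\subset\tau\subset B_n$, it is comparable to $K_1(\mu)$. We measure how far a set $E$ is from being convex by
\[
\lambda(E)=\sup_\sigma\frac{|E\cap\sigma|^2}{|\sigma|},
\]
where $\sigma$ ranges over ellipsoids. Note that $\lambda(E)\le|E|$, that $\lambda$ increases with $E$, and that $\lambda(E)\gtrsim|E|^2/|\tau|$ if $E\subset\tau$.

\begin{proposition}\label{refined}
Under the hypotheses of Theorem \ref{main} there is $\kappa=\kappa(n,q)\in(0,1)$ such that, for $0<\varepsilon\le\kappa$, $\mu\in\M$, and all measurable subsets $E$ of a convex body $\tau$,
\begin{equation}\label{R}
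\eta_\mu(E)\le C_\varepsilon\,K(\mu,\tau)\,|\tau|^\varepsilon\,|E|^{\gamma-\kappa-\varepsilon}\,\lambda(E)^\kappa .
\end{equation}
\end{proposition}

We choose $\kappa<\min(\alpha,\gamma/2)$ so small that the following holds. Whenever integers $\beta,m,b\in[0,n]$ satisfy the inequality in (A) or in (B), they still do after $\gamma m$ is replaced by $(\gamma-2\kappa)m$. We put $\gamma'=\gamma-\kappa-\varepsilon$. We denote the right hand side of \eqref{R}, without the constant, by $\mathcal B_\mu(E,\tau)$. The ratio $\eta_\mu(E)/\mathcal B_\mu(E,\tau)$ is invariant under affine changes of variables.

Suppose that $\supp\mu$ is covered by $N$ translates of the polar of the John ellipsoid of $\tau-\tau$. Then $K(\mu,\tau)\gtrsim N^{-1}\mu(\R^n)|\tau|^\alpha$. Since $\kappa<\alpha$, it follows that
\begin{equation}\label{apriori}
\eta_\mu(E)\le\mu(\R^n)|E|\lesssim N\,\mathcal B_\mu(E,\tau).
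\end{equation}
This proves \eqref{R} for families of dimension zero, whose members have $O(1)$ atoms. We argue by induction on the dimension. So let $\M$ have dimension at most $k\ge1$, and assume \eqref{R} for all families of dimension at most $k-1$.

For a fixed $\mu$ and a fixed convex body $\tau_0$, \eqref{apriori} shows that
\[
\mathcal A(\mu,\tau_0)=\sup_{E\subset\tau\subset\tau_0}\frac{\eta_\mu(E)}{\mathcal B_\mu(E,\tau)}
\]
is finite. Suppose that \eqref{R} fails. Then there are pairs $(\mu_j,\tau_{0,j})$ for which these suprema $\mathcal A_j$ tend to infinity. Choose $E_j\subset\tau_j\subset\tau_{0,j}$ with
\begin{equation}\label{extremal}
\eta_{\mu_j}(E_j)\ge M_j/2,\qquad M_j=\mathcal A_j\,\mathcal B_{\mu_j}(E_j,\tau_j).
\end{equation}
By John's theorem we may assume $B_1\subset\tau_j\subset B_n$. After passing to a subsequence, the probability measures $|E_j|^{-1}1_{E_j}\dd x$ converge weakly to a measure $\nu$ on $B_n$.

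Let $X\subset B_n$ be closed and let $\sigma\supset X$ be a convex body. The pair $(E_j\cap X,\tau_j\cap\sigma)$ competes in the definition of $\mathcal A_j$. Hence the quantity $\Theta(X)=\limsup_j\eta_{\mu_j}(E_j\cap X)/M_j$ satisfies
\begin{align}
\Theta(X)&\le\nu(X)^{\gamma'},\label{cell}\\
\Theta(X)&\lesssim t^{\gamma(n+b)/2-b}\,\nu(X)^{\gamma'}&&\text{if }\operatorname{diam}X\le1/t\le1,\label{smallcell}\\
\Theta(X)&\lesssim h^\varepsilon&&\text{if $X$ lies within $h$ of a hyperplane.}\label{slab}
\end{align}
In \eqref{smallcell} we used Lemma \ref{shrink}.

We apply Proposition \ref{packets} to $\mu_j$ with $L=L_j$. For each fixed $L$, the induction hypothesis and (iii) bound the last term in (ii) by $C_L'\mathcal B_{\mu_j}(E_j,\tau_j)=C_L'M_j/\mathcal A_j$. So if $L_j\to\infty$ slowly enough, this term is $o(M_j)$. By \eqref{extremal}, the operators $G_j$ then satisfy
\begin{equation}\label{lower}
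\|G_j\|_{E_j}^2\gtrsim M_j\qquad\text{for large }j.
\end{equation}
We shall show that this is impossible.

\subsection{Null sets of flags}

Let $\G$ be the compact space of $b$-dimensional planes that meet $B_{n+1}$. Call $\K\subset B_n\times\G$ \emph{elementary} if it is a finite union of products of Borel sets. For such a set put
\[
G_{j,\K}g(z)=G_j\big(g\,1_{\{x:(x,\pi_z)\in\K\}}\big)(z),\qquad
\varrho(\K)=\limsup_jM_j^{-1/2}\|G_{j,\K}\|_{E_j}.
\]
The function $\varrho$ is subadditive on disjoint unions. Intersecting $\K$ with a product amounts to multiplying by indicator functions before and after applying $G_{j,\K}$, so it does not increase $\varrho$. Consequently
\begin{equation}\label{intersect}
\varrho(\K\cap\K')\le N\varrho(\K)\quad\text{if $\K'$ is a disjoint union of $N$ products.}
\end{equation}
By Proposition \ref{packets}(ii), $\varrho(X\times\G)^2\lesssim\Theta(X)$ for closed $X$.

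We call a compact set $\Gamma\subset B_n\times\G$ \emph{null} if for every $\delta>0$ it lies in the interior of an elementary set $\K$ with $\varrho(\K)\le\delta$.

\begin{lemma}\label{glue}
Let $\Gamma_0\subset\Gamma$ be compact. If $\Gamma_0$ is null and every point of $\Gamma\setminus\Gamma_0$ has a null compact neighbourhood in $\Gamma$, then $\Gamma$ is null.
\end{lemma}

\begin{proof}
Choose $\K_0$ for $\Gamma_0$ with $\varrho(\K_0)\le\delta$. The part of $\Gamma$ outside the interior of $\K_0$ is covered by finitely many null sets $\Gamma_1,\dots,\Gamma_N$. By \eqref{intersect} we can successively choose elementary neighbourhoods $\K_i$ of $\Gamma_i$ with
\[
\varrho\big(\K_i\setminus(\K_0\cup\dots\cup\K_{i-1})\big)\le\delta/N.
\]
The union of $\K_0,\dots,\K_N$ satisfies $\varrho\le2\delta$.
\end{proof}

\begin{lemma}\label{null}
Every compact semialgebraic set of flags in $B_n\times\G$ is null.
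\end{lemma}

\begin{proof}
We use induction on the dimension of the set, starting with the empty set. By Lemmas \ref{geometry} and \ref{glue} it suffices to treat a compact semialgebraic subset $\Gamma$ of a simple manifold of flags. We may assume that all compact semialgebraic sets of flags of smaller dimension than this manifold are null. Let $Z'\subset Z$ be the projection of $\Gamma$ to $B_n$. In case (H) the claim follows from \eqref{slab}. So assume (A) or (B), and let $D$ be large. Implicit constants may now depend on $\Gamma$ and $F$, but not on $D$.

\textbf{The partition.} Apply the polynomial partitioning theorem \cite{GK15} to the measure $F_*(\nu|_{Z'})$. It gives a nonzero polynomial $Q$ on $\R^m$ of degree $O(D)$ such that every component $O_i$ of $\{Q\ne0\}$ has measure $O(D^{-m})$. (For a general finite measure, use the ham sandwich theorem in the form in which each of the two open sides has at most half of the mass.) We multiply $Q$ by $O(D)$ affine functions so that each $O_i\cap F(Z')$ has diameter $O(1/D)$.

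A semialgebraic set of dimension at most $\beta$ and bounded complexity meets $O(D^\beta)$ of the cells $O_i$ \cite[Theorem A.2]{ST12}. This applies to the sets $F(C_\pi)$, uniformly in $\pi$.

\textbf{The wall.} The set $\Gamma_0=\{(x,\pi)\in\Gamma:Q(F(x))=0\}$ has smaller dimension than the simple manifold, because $(x,\pi)\mapsto F(x)$ is a submersion. So it is null. Choose an elementary neighbourhood $\K_0$ of $\Gamma_0$ with $\varrho(\K_0)\le1/D$. By compactness there is an open neighbourhood $X_0$ of $Z'\cap\{Q\circ F=0\}$ such that $\Gamma\cap(\overline{X_0}\times\G)$ lies in the interior of $\K_0$.

\textbf{The cells.} The sets $X_i=(Z'\setminus X_0)\cap F^{-1}(O_i)$ are compact, disjoint, and finite in number. The sets
\[
\mathcal P_i=\{\pi:(x,\pi)\in\Gamma\text{ for some }x\in X_i\}
\]
are compact, and each plane belongs to $O(D^\beta)$ of them. Choose closed neighbourhoods $X_i^+$ and $\mathcal P_i^+$ of these sets. If they are small enough, then the $X_i^+$ are disjoint, $\nu(X_i^+)\lesssim D^{-m}$, and each plane belongs to $O(D^\beta)$ of the $\mathcal P_i^+$. In case (B) the map $F$ is bi-Lipschitz on $Z'$, so we also have $\operatorname{diam}X_i^+\lesssim1/D$.

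Put $\K_1=\bigcup_iX_i^+\times\mathcal P_i^+$. For $g\in L^2(E_j)$, the Cauchy--Schwarz inequality and Proposition \ref{packets}(ii) give
\[
\|G_{j,\K_1}g\|_2^2\lesssim D^\beta\sum_i\|G_j(g1_{X_i^+})\|_2^2\lesssim D^\beta\max_i\eta_{\mu_j}(E_j\cap X_i^+)\,\|g\|_2^2 .
\]
By \eqref{cell} and \eqref{smallcell},
\[
\varrho(\K_1)^2\lesssim
\begin{cases}
D^{\beta-\gamma'm}&\text{in case (A)},\\
D^{\beta+\gamma(n+b)/2-b-\gamma'm}&\text{in case (B)}.
\end{cases}
\]
By the choice of $\kappa$, the relevant exponent is negative.

Let $\K$ be the set that agrees with $\K_0$ over $X_0$ and with $\K_1$ over the complement of $X_0$. It contains $\Gamma$ in its interior, because the points of $\Gamma$ over $\partial X_0$ are interior to both $\K_0$ and $\K_1$. Moreover $\varrho(\K)\le\varrho(\K_0)+\varrho(\K_1)$, which tends to zero as $D\to\infty$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{refined}]
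By Lemma \ref{null} the set of all flags in $B_n\times\G$ is null. A pair $(x,\pi)$ with $x\notin\pi$ has a product neighbourhood with $\varrho=0$, by Proposition \ref{packets}(i) and since $L_j\to\infty$. By Lemma \ref{glue} the whole space $B_n\times\G$ is null. This means that $\|G_j\|_{E_j}^2=o(M_j)$, which contradicts \eqref{lower}.
\end{proof}

\section{Removal of the loss}\label{removal}

In this section we prove \eqref{lorentz}. We may assume that $0<K(\mu)<\infty$, and by homogeneity that $K(\mu)=1$. Then $\mu(\theta)\lesssim|\theta|^\alpha$ for all convex bodies $\theta$. Inner products and norms of Fourier transforms are taken in $L^2(\mu)$.

\subsection{Almost orthogonality}

For an ellipsoid $\sigma$ let $L\sigma$ denote its dilate about its centre. Then
\[
d(\sigma,\sigma')=\log_2\min\{L\ge1:\sigma\subset L\sigma',\ \sigma'\subset L\sigma\}
\]
is a metric on the set of ellipsoids.

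\begin{lemma}\label{orthogonal}
There is $\delta=\delta(n,q)>0$ with the following property. If $|g|\le|\sigma|^{-1/p}1_\sigma$ and $|g'|\le|\sigma'|^{-1/p}1_{\sigma'}$, then
\[
|\langle\widehat g,\widehat{g'}\rangle|\lesssim2^{-\delta d(\sigma,\sigma')}.
\]
\end{lemma}

\begin{proof}
Write $\sigma=x_0+\sigma_0$ with $\sigma_0$ centred, and similarly for $\sigma'$. Tile frequency space by translates $\theta$ of a box comparable to the polar of $\sigma_0$. Let $0<\rho<1$, and call a tile \emph{heavy} if $\mu(\theta)\ge\rho|\theta|^\alpha$. By Sobolev's embedding and Plancherel's theorem,
\[
\sum_\theta\sup_\theta|\widehat g|^2\lesssim|\sigma|\,\|g\|_2^2\le|\sigma|^\alpha .
\]
Hence $\|\widehat g\|\lesssim1$, and the restriction of $\widehat g$ to the tiles that are not heavy has norm $O(\rho^{1/2})$. We treat $g'$ in the same way, with tiles $\theta'$.

\textbf{There are few heavy tiles.} After rescaling, the tiles are unit cubes and still $K(\mu)=1$. The set $Y=\{\zeta:\mu(\zeta+B_n)\ge\rho\}$ contains the heavy tiles. By (P3) it is definable in $\R_{\rm an,exp}$, uniformly in all parameters.

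Suppose that the projection of $Y$ to a coordinate axis contains an interval of length $R\gg1$. By definable choice and the monotonicity theorem, $Y$ contains a $C^1$ arc of length $\sim R$ on which each component of the unit tangent is monotone. Cut it into about $R^{1/2}$ arcs of equal length. On one of them the tangent varies by $O(R^{-1/2})$, so this arc lies within $O(1)$ of a segment of length $\sim R^{1/2}$. The Knapp condition for a tube around the segment gives $\rho R^{1/2}\lesssim R^{\alpha/2}$, that is, $R\lesssim\rho^{-2/\gamma}$.

Each projection of $Y$ is a union of $O(1)$ intervals. So there are $O(\rho^{-2n/\gamma})$ heavy tiles.

\textbf{A pair of tiles.} We use the stationary set method of Basu, Guo, Zhang, and Zorin-Kranich \cite{BGZZ}. For $x\in\sigma-\sigma'$ put
\[
S(s)=\mu\big(\theta\cap\theta'\cap\{s\le x\cdot\xi\le s+1\}\big).
\]
By Fubini's theorem, $\int e^{-is}S(s)\dd s$ is a fixed nonzero multiple of $\int_{\theta\cap\theta'}e^{-ix\cdot\xi}\dd\mu$. By (P3) the function $S$ has $O(1)$ intervals of monotonicity. Hence both integrals are $O(\sup S)$.

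The convex set in the definition of $S(s)$ lies in a translate of a bounded multiple of the polar of
\[
H=\operatorname{conv}(\sigma_0\cup\sigma_0'\cup\{\pm x\}).
\]
So $\sup S\lesssim|H|^{-\alpha}$. Let $L=2^{d(\sigma,\sigma')}$. We may assume that $L$ is large and, by symmetry, that $\sigma\not\subset(L/2)\sigma'$. Since $x_0-x_0'+\sigma_0\subset4H$, the body $H$ contains a point outside $(L/8)\sigma_0'$. Therefore $|H|\gtrsim L|\sigma'|$. Also $|H|\ge|\sigma|$, and so $|H|\gtrsim(L|\sigma||\sigma'|)^{1/2}$. As $\|g\|_1\le|\sigma|^{\alpha/2}$ and $\|g'\|_1\le|\sigma'|^{\alpha/2}$, we obtain
\[
\Big|\int_{\theta\cap\theta'}\widehat g\,\overline{\widehat{g'}}\dd\mu\Big|\lesssim L^{-\alpha/2}.
\]

Altogether $|\langle\widehat g,\widehat{g'}\rangle|\lesssim\rho^{1/2}+\rho^{-4n/\gamma}L^{-\alpha/2}$. We take $\rho$ to be a small negative power of $L$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

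Let $f\in\mathcal S(\R^n)$. Using its decreasing rearrangement we write
\[
f=\sum_{l\in\mathbb Z}a_lg_l,\qquad |g_l|\le2^{-l/p}1_{E_l},\qquad |E_l|\le2^l,\qquad \sum_la_l^2\lesssim\|f\|_{L^{p,2}}^2 .
\]

\textbf{Step 1. Sorting by convexity.} Fix $l$, and put $v=2^l$ and $E^{(0)}=E_l$. Suppose that $E^{(j)}$ has been defined and $\lambda(E^{(j)})\le2^{-j}v$. Put $J=2^{j+1}$. As long as the current set $E$ satisfies $|E\cap\sigma|^2>v|\sigma|/J$ for some ellipsoid $\sigma$, we remove $E\cap\sigma$ from it.

Such an ellipsoid satisfies $v/J\le|\sigma|\le Jv$, and the removed set has measure at least $v/J$. So the process stops after at most $J$ steps. It leaves a set $E^{(j+1)}$ with $\lambda(E^{(j+1)})\le v/J$. The intersection of all the $E^{(j)}$ has measure zero.

Thus $g_l=\sum_{j\ge0}g_{l,j}$, where $g_{l,j}$ is the restriction of $g_l$ to $E^{(j)}\setminus E^{(j+1)}$. Each $g_{l,j}$ is a sum of at most $J$ disjointly supported \emph{pieces}. A piece is bounded by $J|\sigma|^{-1/p}1_\sigma$, where $\sigma$ is its ellipsoid.

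\textbf{Step 2. Clusters.} Fix $l$ and $j$, and put $\Lambda=5(j+1)/\delta$. We group the pieces by the ball growing procedure of Awerbuch \cite{Aw85}. Pick a piece, and let $n_i$ be the number of pieces whose ellipsoids lie within distance $i\Lambda$ of its ellipsoid. Since $1\le n_i\le J$, there is an integer $0\le i\le4/\kappa$ with $n_{i+1}\le J^{\kappa/4}n_i$. These $n_i$ pieces form a \emph{cluster}. We set the other $n_{i+1}-n_i$ pieces aside and continue with the remaining ones.

This produces a \emph{class} of clusters at mutual distances greater than $\Lambda$. The class contains at least a fraction $J^{-\kappa/4}$ of the pieces. Repeating the procedure with the pieces set aside, we exhaust all pieces with $O((j+1)J^{\kappa/4})$ classes.

A cluster is supported in an ellipsoid $\tau$ with $|\tau|\le J^{C_0}v$, where $C_0\ge1$ depends only on $n$ and $q$. Let $E\subset E^{(j)}$ be the union of its removed sets, and let $g_E$ be the sum of its pieces. Proposition \ref{refined} with $\varepsilon=\kappa/(4C_0)$ gives
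\[
\|\widehat{g_E}\|^2\lesssim(J^{C_0}v)^\varepsilon\,v^{\gamma-\kappa-\varepsilon}\,(v/J)^\kappa\,v^{-2/p}|E|=J^{-3\kappa/4}\,\frac{|E|}v .
\]
The sets $E$ are disjoint, so these terms add up to $O(J^{-3\kappa/4})$. By Lemma \ref{orthogonal}, the inner products between different clusters of one class add up to $O(J^42^{-\delta\Lambda})=O(J^{-1})$. So each class has norm $O(J^{-3\kappa/8})$. Summing over the classes we get
\begin{equation}\label{single}
\|\widehat{g_{l,j}}\|\lesssim(j+1)\,2^{-\kappa j/8}.
\end{equation}

\textbf{Step 3. Summation.} Comparing volumes, we see that the ellipsoids of $g_{l,j}$ and of $g_{l',j}$ are at distance at least $(|l-l'|-2j-2)/n$. By \eqref{single} and Lemma \ref{orthogonal},
\[
|\langle\widehat{g_{l,j}},\widehat{g_{l',j}}\rangle|\lesssim\min\big\{(j+1)^22^{-\kappa j/4},\ 2^{Cj-\delta|l-l'|/n}\big\}.
\]
The sum of the right hand side over $l'$ is $O((j+1)^32^{-\kappa j/4})$. Schur's test gives
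\[
\Big\|\sum_la_l\widehat{g_{l,j}}\Big\|\lesssim(j+1)^{3/2}\,2^{-\kappa j/8}\Big(\sum_la_l^2\Big)^{1/2}.
\]
The decomposition of $f$ converges in $L^1$ and $\mu$ is finite, so we may sum this estimate over $j\ge0$. This proves \eqref{lorentz}, and with it Theorem \ref{main}. \qed

\begin{thebibliography}{99}

\bibitem{Aw85} B. Awerbuch, \emph{Complexity of network synchronization.} J. ACM 32 (1985), 804--823.

\bibitem{BGZZ} S. Basu, S. Guo, R. Zhang, P. Zorin-Kranich, \emph{A stationary set method for estimating oscillatory integrals.} arXiv:2103.08844.

\bibitem{CKZ13} A. Carbery, C. Kenig, S. Ziesler, \emph{Restriction for homogeneous polynomial surfaces in $\R^3$.} Trans. Amer. Math. Soc. 365 (2013), 2367--2407.

\bibitem{CZ02} A. Carbery, S. Ziesler, \emph{Restriction and decay for flat hypersurfaces.} Publ. Mat. 46 (2002), 405--434.

\bibitem{CM11} R. Cluckers, D.J. Miller, \emph{Stability under integration of sums of products of real globally subanalytic functions and their logarithms.} Duke Math. J. 156 (2011), 311--348.

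\bibitem{CLR00} G. Comte, J.-M. Lion, J.-P. Rolin, \emph{Nature log-analytique du volume des sous-analytiques.} Illinois J. Math. 44 (2000), 884--888.

\bibitem{vdD98} L. van den Dries, \emph{Tame Topology and O-minimal Structures.} Cambridge University Press, 1998.

\bibitem{Grl81} A. Greenleaf, \emph{Principal curvature and harmonic analysis.} Indiana Univ. Math. J. 30 (1981), 519--537.

\bibitem{Gr19} P.T. Gressman, \emph{On the Oberlin affine curvature condition.} Duke Math. J. 168 (2019), 2075--2126.

\bibitem{Gu16} L. Guth, \emph{A restriction estimate using polynomial partitioning.} J. Amer. Math. Soc. 29 (2016), 371--413.

\bibitem{GK15} L. Guth, N.H. Katz, \emph{On the Erd\H{o}s distinct distances problem in the plane.} Ann. of Math. 181 (2015), 155--190.

\bibitem{IM16} I.A. Ikromov, D. M\"uller, \emph{Fourier Restriction for Hypersurfaces in Three Dimensions and Newton Polyhedra.} Princeton University Press, 2016.

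\bibitem{Io99} A. Iosevich, \emph{Fourier transform, $L^2$ restriction theorem, and scaling.} Boll. Unione Mat. Ital. Sez. B (8) 2 (1999), 383--387.

\bibitem{KPV91} C. Kenig, G. Ponce, L. Vega, \emph{Oscillatory integrals and regularity of dispersive equations.} Indiana Univ. Math. J. 40 (1991), 33--69.

\bibitem{Li22} J. Li, \emph{$L^2$ affine Fourier restriction theorems for smooth surfaces in $\R^3$.} arXiv:2210.15015.

\bibitem{LR97} J.-M. Lion, J.-P. Rolin, \emph{Th\'eor\`eme de pr\'eparation pour les fonctions logarithmico-exponentielles.} Ann. Inst. Fourier 47 (1997), 859--884.

\bibitem{MVV96} A. Moyua, A. Vargas, L. Vega, \emph{Schr\"odinger maximal function and restriction properties of the Fourier transform.} Internat. Math. Res. Notices (1996), 793--815.

\bibitem{Ob00} D.M. Oberlin, \emph{Convolution with measures on hypersurfaces.} Math. Proc. Cambridge Philos. Soc. 129 (2000), 517--526.

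\bibitem{Pa19} L. Palle, \emph{Mixed norm Strichartz-type estimates for hypersurfaces in three dimensions.} arXiv:1905.09529.

\bibitem{Pa20} L. Palle, \emph{Strichartz estimates for mixed homogeneous surfaces in three dimensions.} arXiv:2004.07751.

\bibitem{PW06} J. Pila, A.J. Wilkie, \emph{The rational points of a definable set.} Duke Math. J. 133 (2006), 591--616.

\bibitem{Ro94} E. Rogora, \emph{Varieties with many lines.} Manuscripta Math. 82 (1994), 207--226.

\bibitem{Sj74} P. Sj\"olin, \emph{Fourier multipliers and estimates of the Fourier transform of measures carried by smooth curves in $\R^2$.} Studia Math. 51 (1974), 169--182.

\bibitem{ST12} J. Solymosi, T. Tao, \emph{An incidence theorem in higher dimensions.} Discrete Comput. Geom. 48 (2012), 255--280.

\bibitem{Str77} R.S. Strichartz, \emph{Restrictions of Fourier transforms to quadratic surfaces and decay of solutions of wave equations.} Duke Math. J. 44 (1977), 705--714.

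\bibitem{Ta99} T. Tao, \emph{The Bochner--Riesz conjecture implies the restriction conjecture.} Duke Math. J. 96 (1999), 363--375.

\bibitem{To75} P.A. Tomas, \emph{A restriction theorem for the Fourier transform.} Bull. Amer. Math. Soc. 81 (1975), 477--478.

\end{thebibliography}
\end{document}
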